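\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,bm,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}
\setlist[enumerate]{leftmargin=*,label=\rm(\arabic*)}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\varepsilon}
\newcommand{\bl}{\bm{\ell}}
\newcommand{\ba}{\bm{\alpha}}
\newcommand{\bw}{\bm{w}}
\newcommand{\bx}{\bm{x}}
\newcommand{\by}{\bm{y}}
\newcommand{\bo}{\bm{\omega}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cJ}{\mathcal J}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fP}{\mathfrak P}

\title{Sums of four polygonal numbers of growing order}
\author{Claude}
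\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study weighted sums of four $m$-gonal numbers with nonnegative indices when $m$ grows with the integer $n$ to be represented. For arbitrary weights, we prove the local-global principle for $n\geq Cm^3$ and an asymptotic formula for $n\geq m^3(\log m)^{100}$. The first range is optimal, and the asymptotic formula can fail in it. For $4\nmid m$, we show that $(\frac14+o(1))m^3$ positive integers are not sums of four $m$-gonal numbers, and that the largest of them is $(2+o(1))m^3$. This gives the sharp form of a theorem of Legendre.
\end{abstract}
\maketitle

\section{Introduction and statement of results}

The question of how many polygonal numbers are needed to represent an integer goes back to Fermat. For $m\geq3$ and $\ell\in\N_0$, write
\[
p_m(\ell):=(m-2)\frac{\ell(\ell-1)}{2}+\ell .
\]
Cauchy \cite{Cauchy} proved Fermat's claim that $m$ of these numbers always suffice. Large integers need far fewer: Legendre \cite{Legendre} showed that for odd $m$, every $n\geq28(m-2)^3$ is a sum of four $m$-gonal numbers. Meng and Sun \cite{MengSun} extended this to $m\equiv2\pmod 4$, and they showed that there are infinitely many exceptions if $4\mid m$. Guy \cite{Guy} asked for a study of the integers that are not sums of four polygonal numbers.

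For $\ba\in\N^4$, set
\[
r_{m,\ba}(n):=\#\Big\{\bl\in\N_0^4:\sum_{1\leq i\leq4}\alpha_ip_m(\ell_i)=n\Big\},
\]
and let $r^*_{m,\ba}(n)$ be the corresponding count over $\Z^4$. Bringmann, Jang, Kane, and Tse \cite{BJKT} used false theta functions and Kloosterman's Circle Method to prove that, for fixed $m$,
\begin{equation}\label{eqn:BJKT}
r_{m,\ba}(n)=\frac1{16}r^*_{m,\ba}(n)+O\left(n^{\frac{15}{16}+\e}\right).
\end{equation}
To decide which integers are represented, one must know how large $n$ has to be in terms of $m$.

Completing the square turns this into the problem of representing
\begin{equation}\label{eqn:Nintro}
N:=8(m-2)n+(m-4)^2\sum_{1\leq i\leq4}\alpha_i
\end{equation}
by $\sum\alpha_ix_i^2$, with $\bx$ in a given class modulo $M=2(m-2)$. Sardari \cite{Sardari} solved such problems in four variables for $N\gg M^{6+\e}$, which corresponds to $n\gg m^{5+\e}$. He conjectured that $N\gg M^{4+\e}$ is enough. The archimedean form of this conjecture would follow from a twisted version of Linnik's conjecture on sums of Kloosterman sums \cite{BKS}.

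Thresholds of order $m^3$ are known for some special $\ba$ by work of Meng and Sun \cite{MengSun}. For indices in $\Z$, see also Kim \cite{Kim} and Li and Wang \cite{LiWang}. Park \cite{Park1,Park2} treated general weights when there are more than four summands.

The goal of this paper is to find the correct range for every $\ba\in\N^4$. Let $\fS_{m,\ba}(n):=\prod_p\beta_p$, where
\[
\beta_p:=\lim_{t\to\infty}p^t\operatorname{vol}\Big\{\bl\in\Z_p^4:\sum_{1\leq i\leq4}\alpha_ip_m(\ell_i)\equiv n\pmod{p^t}\Big\}.
\]
For $s\in\N$, we call $n$ \emph{$s$-admissible} if it is represented over $\Z_p$ for every prime $p$, and $p^s\nmid N$ whenever $\sum\alpha_ix_i^2$ is anisotropic over $\Q_p$. A condition of the second kind is needed already for fixed $m$, as the case $4\mid m$ above shows.

\begin{theorem}\label{thm:main}
Fix $\ba\in\N^4$ and $s\in\N$. Let $m\geq3$, and let $n$ be $s$-admissible.
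\begin{enumerate}
\item There is a constant $C=C(\ba,s)$ such that $r_{m,\ba}(n)>0$ if $n\geq Cm^3$.
\item Uniformly for $n\geq m^3(\log m)^{100}$, we have, as $n\to\infty$,
\[
r_{m,\ba}(n)\sim\frac1{16}r^*_{m,\ba}(n)\sim\frac{\pi^2\,\fS_{m,\ba}(n)}{4\sqrt{\alpha_1\alpha_2\alpha_3\alpha_4}}\,\frac{n}{(m-2)^2}.
\]
\end{enumerate}
\end{theorem}

The exponent $3$ and the number of summands are both optimal. One might expect the proportion $\frac1{16}$ to appear as soon as $\frac n{m^3}\to\infty$, but this is false. We write $\bm1:=(1,1,1,1)$.

\begin{theorem}\label{thm:sharp}
\leavevmode
\begin{enumerate}
\item For every $\ba\in\N^4$, there exist $s\in\N$ and $c>0$ such that for all large $m$, at least $cm^3$ positive integers $n$ are $s$-admissible and have $r_{m,\ba}(n)=0$.
\item For all $C,\e>0$, there are arbitrarily large odd $m$ and integers $n,n'\geq Cm^3$ with
\[
r_{m,\bm1}(n)>(1-\e)r^*_{m,\bm1}(n),\qquad r_{m,\bm1}(n')<\e\, r^*_{m,\bm1}(n').
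\]
\item For every $C>0$, only $O_C(m^3(\log m)^{-\frac12})$ integers $n\leq Cm^3$ are sums of three $m$-gonal numbers.
\end{enumerate}
\end{theorem}

Without weights, we can determine the constants. This answers Guy's question asymptotically, and it replaces Legendre's $28$ by the best possible value. Let $\mathcal E_\kappa(m)$ be the set of positive integers that are not sums of $\kappa$ numbers $p_m(\ell)$ with $\ell\in\N_0$.

\begin{theorem}\label{thm:Legendre}
Let $m\to\infty$.
\begin{enumerate}
\item If $4\nmid m$, then
\[
\max\mathcal E_4(m)\sim2m^3,\qquad\#\mathcal E_4(m)\sim\frac{m^3}{4}.
\]
\item For fixed $\kappa\geq5$, we have
\[
\max\mathcal E_\kappa(m)\sim\frac{m^3}{2(\sqrt\kappa-1)^2},\qquad\#\mathcal E_\kappa(m)\sim\frac{m^3}{6(\sqrt\kappa-1)^2}.
\]
\end{enumerate}
\end{theorem}

\begin{rem}
The formulas in (2) would predict the constants $\frac12$ and $\frac16$ for $\kappa=4$. The discrepancy is caused by the integers that are not sums of three squares.
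\end{rem}

Our argument does not require a diagonal form. It gives Sardari's conjectured exponent, with no $\e$, for residue classes that are multiples of a fixed vector.

\begin{corollary}\label{cor:strong}
Fix a positive definite integral quaternary form $Q$, a nonzero $\bw\in\Z^4$, a nonempty open subset $\mathcal O$ of the ellipsoid $Q=1$, and $s\in\N$. There is a constant $C$ with the following property. Let $\gcd(r,M)=1$ and $N\geq CM^4$. Suppose that $Q$ represents $N$ on $r\bw+M\Z_p^4$ for every $p$, and that $p^s\nmid N$ for every anisotropic prime $p$. Then there exists $\bx\in\Z^4$ with
\[
Q(\bx)=N,\qquad\bx\equiv r\bw\pmod M,\qquad\frac{\bx}{\sqrt N}\in\mathcal O.
\]
\end{corollary}

We begin, as Cauchy and Legendre did, by fixing the value of $\sum\alpha_i\ell_i$. This cuts the solution set into about $\sqrt{n/m^3}$ slices. Li and Wang \cite{LiWang} used the same decomposition to write $r^*_{m,\ba}(n)$ as a sum of class numbers for certain $\ba$. Each slice is a ternary problem whose level does not depend on $m$, so the work of Iwaniec \cite{Iwaniec}, Duke \cite{Duke}, and Duke and Schulze-Pillot \cite{DSP} applies to it.

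Two difficulties remain. We must find a slice with no local or spinor obstruction among boundedly many candidates. We must also average values $L(1,\chi)$ over a family whose size may be only a power of the logarithm of the conductor.

\begin{rem}
For the averaging, we use the recent theorem \cite{OpenAI} that Dirichlet $L$-functions have no zeros with real part greater than $\frac78$. Of the results stated above, only Theorem \ref{thm:main} (2) needs it; Siegel's theorem suffices for the others. We do not settle Sardari's conjecture for arbitrary residue classes, and we do not obtain a power saving as in \eqref{eqn:BJKT}.
\end{rem}

The paper is organized in the following way. Section \ref{sec:slices} introduces the slices, and Section \ref{sec:one} counts the points on one of them. In Section \ref{sec:average}, we average the local densities over all slices. We prove Theorem \ref{thm:main} and Corollary \ref{cor:strong} in Section \ref{sec:main}, Theorem \ref{thm:sharp} in Section \ref{sec:sharp}, and Theorem \ref{thm:Legendre} in Section \ref{sec:Legendre}.

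\section{Polygonal numbers and ternary slices}\label{sec:slices}

Let $S$ be a positive definite symmetric integral $4\times4$ matrix with determinant $d$. Put $\langle\bx,\by\rangle:=\bx^TS\by$ and $Q(\bx):=\langle\bx,\bx\rangle$. Fix a nonzero $\bw\in\Z^4$ such that $Q(\bl)\equiv\langle\bl,\bw\rangle\pmod2$ for all $\bl\in\Z^4$, and set
\[
A:=Q(\bw),\qquad B(\bl):=\langle\bl,\bw\rangle,\qquad G(\bl):=\frac{Q(\bl)-B(\bl)}2,\qquad D:=2Ad.
\]
For coprime integers $U\geq1$ and $V$ with $|V|\leq U$, we study the equation
\begin{equation}\label{eqn:F}
F(\bl):=UG(\bl)+VB(\bl)=n.
\end{equation}
Polygonal numbers correspond to $S=\operatorname{diag}(\ba)$, $\bw=\bm1$, and $(U,V)=(m-2,1)$. Throughout, implied constants and the word ``bounded'' may depend on $S$, $\bw$, and $s$, but never on $U$, $V$, or $n$.

Setting
\[
\bx(\bl):=2U\bl-(U-2V)\bw,\qquad N:=8Un+A(U-2V)^2,
\]
we see that \eqref{eqn:F} is equivalent to $Q(\bx(\bl))=N$. This agrees with \eqref{eqn:Nintro} in the polygonal case. We define $\beta_p$, $\fS=\prod_p\beta_p$, and $s$-admissibility for \eqref{eqn:F} as in the introduction.

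For $k,b\in\Z$, define the \emph{slice} and its discriminant by
\[
\cS(k,b):=\{\bl\in\Z^4:G(\bl)=k,\ B(\bl)=b\},\qquad\Delta=\Delta(k,b):=A(2k+b)-b^2.
\]
The ternary lattice $\Lambda:=\Z^4\cap\bw^\perp$ has determinant dividing $Ad$. The set
\[
X_b:=\{A\bl-b\bw:\bl\in\Z^4,\ B(\bl)=b\}\subseteq\Lambda
\]
is either empty or a coset of $A\Lambda$, and it depends only on $b$ modulo $A$. The map $\bl\mapsto A\bl-b\bw$ gives a bijection
\begin{equation}\label{eqn:bijection}
\cS(k,b)\longrightarrow\{\by\in X_b:Q(\by)=A\Delta\}.
\end{equation}
Thus a slice is empty if $\Delta<0$, and it has at most one point if $\Delta=0$. For $\Delta>0$, let
\[
\bo(\bl):=\frac{A\bl-b\bw}{\sqrt{A\Delta}}\in\Omega:=\{\bo\in\R^4:\langle\bo,\bw\rangle=0,\ Q(\bo)=1\}.
\]

Choose $U',V'\in\Z$ with $UU'+VV'=1$. The solutions of \eqref{eqn:F} form the disjoint union of the slices $\cS(k_j,b_j)$ with $j\in\Z$, where
\[
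(k_j,b_j):=(U'n+Vj,\,V'n-Uj).
\]
Write $\Delta_j:=\Delta(k_j,b_j)$, $h_j:=2Ub_j-A(U-2V)$, and $u_j:=h_j/\sqrt{AN}$. Expanding gives
\begin{equation}\label{eqn:Delta}
4U^2\Delta_j=AN-h_j^2=AN\left(1-u_j^2\right).
\end{equation}
For $\bl\in\cS(k_j,b_j)$ with $\Delta_j>0$, it follows that
\begin{equation}\label{eqn:polar}
\frac{\bx(\bl)}{\sqrt N}=u_j\frac{\bw}{\sqrt A}+\sqrt{1-u_j^2}\;\bo(\bl).
\end{equation}
The $u_j$ form an arithmetic progression with spacing $\frac2J$, where $J:=\sqrt{AN}/U^2$. Hence $\cJ:=\{j:|u_j|<1\}$ is an interval of $J+O(1)$ integers. If $n\geq U^3$, then $J\asymp\sqrt{n/U^3}$.

For $t\in\N$, we call a slice \emph{$t$-regular} if $\Delta>0$, if $p^t\nmid\Delta$ for all $p\mid D$, and if the largest divisor of $\Delta$ coprime to $D$ is not a square. The last condition excludes spinor exceptions. The next lemma shows that it can be forced by a congruence on $j$ to a fixed modulus.

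\begin{lemma}\label{lem:poly}
Let $p$ be a prime.
\begin{enumerate}
\item If $p\nmid D$, then $\Delta_j$ is a nonconstant polynomial in $j$ modulo $p$. If also $p\nmid N$, then $\big|\sum_{j\bmod p}\big(\frac{\Delta_j}p\big)\big|\leq1$.
\item We have $\operatorname{vol}\{j\in\Z_p:p^t\mid\Delta_j\}\ll_pp^{-\frac t2}$.
\item If $p\equiv-1\pmod{8D}$, then $\big(\frac{\Delta_j}p\big)=-1$ for at least $\frac p3$ classes $j$ modulo $p$. For $j\in\cJ$ in these classes, the largest divisor of $\Delta_j$ coprime to $D$ is not a square.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\Delta_j=-U^2j^2+c_1j+c_0$ with $c_1\equiv2AV\pmod U$.

(1) If $p\mid U$, then $\Delta_j$ is linear and nonconstant modulo $p$, and the sum vanishes. Otherwise $\Delta_j$ is quadratic modulo $p$, and by \eqref{eqn:Delta} it has distinct roots if $p\nmid N$. The sum is then $\pm1$.

(2) If $j$ and $j'$ lie in the set, then $p^t\mid(j-j')(c_1-U^2(j+j'))$. One of the two factors is therefore divisible by $p^{\lceil t/2\rceil}$. If $v_p(U)\leq v_p(2A)$, then each possibility confines $j'$ to a set of volume $O_p(p^{-t/2})$. If $v_p(U)>v_p(2A)$, then the second factor has valuation $v_p(2A)$, so only the first possibility occurs for large $t$.

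(3) If $p\mid U$ or $p\nmid N$, then the proof of (1) gives at least $\frac{p-3}2\geq\frac p3$ nonresidues. In the remaining case, $4U^2\Delta_j\equiv-h_j^2\pmod p$. Since $p\equiv3\pmod4$, this is a nonresidue for $p-1$ classes. By quadratic reciprocity, every prime dividing $D$ is a square modulo $p$. This gives the last claim.
\end{proof}

We apply (3) to an arbitrarily large fixed set of primes and use the Chinese Remainder Theorem. Together with (2), this shows that for fixed $t$ and $J\to\infty$,
\begin{equation}\label{eqn:irregular}
\#\{j\in\cJ:\cS(k_j,b_j)\text{ is not $t$-regular}\}\leq\left(O\left(2^{-\frac t2}\right)+o(1)\right)J.
\end{equation}

\section{Counting points on one slice}\label{sec:one}

\subsection{Local densities}
The map $(G,B)$ is a submersion wherever $\bl$ is not proportional to $\bw$, and in particular wherever $\Delta\neq0$. Let $\sigma_\infty(k,b)$ be the density of the image of Lebesgue measure on $\R^4$ under this map. Define $\sigma_p(k,b)$ in the same way from Haar measure on $\Z_p^4$.

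\begin{lemma}\label{lem:densities}
\leavevmode
\begin{enumerate}
\item For $\Delta>0$, we have $\sigma_\infty(k,b)=\frac{4\pi\sqrt\Delta}{A\sqrt d}$.
\item For each $p$, the function $\sigma_p$ is bounded and locally constant on the set where $\Delta\neq0$. In particular, for every $t$ there exists $t'$ such that on the set where $p^t\nmid\Delta$, it depends only on $(k,b)$ modulo $p^{t'}$.
\item If $p\nmid D$, then $|\sigma_p(k,b)-1|\leq\frac1p$. If $p\nmid D\Delta$, then $\sigma_p(k,b)=1+\frac1p\big(\frac{-d\Delta}p\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) In coordinates orthonormal for $Q$, Lebesgue measure acquires the factor $d^{-\frac12}$. The coordinate along $\bw$ is $b/\sqrt A$, and the other three lie on a sphere of radius $\sqrt{\Delta/A}$. So $(Q,B)$ has density $2\pi\sqrt{\Delta/A}/\sqrt{Ad}$. Passing to $(G,B)$ doubles this.

(2) A $p$-adic submersion on a compact open set has locally constant density. By the local form of \eqref{eqn:bijection}, $\sigma_p(k,b)$ is at most a constant times the density of representations of $A\Delta$ by $\Lambda\otimes\Z_p$. Primitive representations have bounded density. In three variables, those divisible exactly by $p^i$ therefore contribute $O(p^{-i})$.

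(3) Here $\Z_p^4=(\Lambda\otimes\Z_p)\perp\Z_p\bw$. Hence $\sigma_p(k,b)=\rho(\Delta/A)$, where $\rho$ is the density of a unimodular ternary form of determinant $d/A$. Counting modulo $p$ and lifting gives the formula for $p\nmid\Delta$. It also gives $\rho(c)=1-p^{-2}$ if $p\,\|\,c$, and $\rho(c)=1-p^{-2}+p^{-1}\rho(c/p^2)$ if $p^2\mid c$. The bound follows by induction.
\end{proof}

For integers $k,b$ with $\Delta>0$, put
\[
\fP(k,b):=\prod_{p\nmid D}\sigma_p(k,b),
\]
with the primes taken in increasing order. By \cite{OpenAI}, no Dirichlet $L$-function has a zero with real part greater than $\frac78$. For a nonprincipal character $\chi$ modulo $L$, the explicit formula then gives $\sum_{p\leq x}\chi(p)\log p\ll x^{\frac78}\log^2(Lx)$. By partial summation,
\begin{equation}\label{eqn:tail}
\sum_{p>y}\frac{\chi(p)}p\ll y^{-\frac18}\log^2(Ly)\qquad(y\geq2).
\end{equation}
Taking $\chi=\big(\frac{-4d\Delta}{\cdot}\big)$ and $y=2+(\log\Delta)^{20}$ yields
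\begin{equation}\label{eqn:lower}
\fP(k,b)\gg_\e\Delta^{-\e}.
\end{equation}
This bound also follows from Siegel's theorem.

\subsection{Equidistribution}
We use the following result. It combines the bounds of Iwaniec \cite{Iwaniec} and Duke \cite{Duke} with the Shimura lift; see \cite{DSP}, or \cite{BlomerHarcos} for a stronger version.

\begin{lemma}\label{lem:Duke}
Let $\nu\in\N_0$ and $4\mid L$, and let $\sum_{c\geq1}a(c)e^{2\pi ic\tau}$ be a cusp form of weight $\nu+\frac32$ on $\Gamma_1(L)$. Suppose that $\gcd(c,L)=1$, and if $\nu=0$ that $c$ is not a square. Then
\[
a(c)\ll c^{\frac\nu2+\frac{13}{28}+\e},
\]
with a constant depending on the form and on $\e$.
\end{lemma}

Let $d\bo$ be the invariant probability measure on $\Omega$.

\begin{proposition}\label{prop:slice}
\leavevmode
\begin{enumerate}
\item If $\Delta>0$, then $\#\cS(k,b)\ll\sqrt\Delta\,\fP(k,b)$.
\item Fix $t\in\N$ and a compact set $\mathcal K$ of continuous functions on $\Omega$. Uniformly for $\varphi\in\mathcal K$ and $t$-regular slices with $\Delta\to\infty$, we have
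\[
\sum_{\bl\in\cS(k,b)}\varphi(\bo(\bl))=\sigma_\infty(k,b)\prod_p\sigma_p(k,b)\int_\Omega\varphi\,d\bo+o\left(\sqrt\Delta\,\fP(k,b)\right).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
(1) By \eqref{eqn:bijection}, $\#\cS(k,b)$ is at most the number of representations of $A\Delta$ by $\Lambda$. This is at most a constant times the average over the genus of $\Lambda$. Siegel's formula gives the claim, because the densities at $p\mid D$ are bounded.

(2) Let $P$ be a harmonic polynomial of degree $\nu$ on $\bw^\perp$. By \cite[Proposition 2.1]{Shimura}, the series
\[
\sum_{\by\in X_b}P(\by)e^{2\pi iQ(\by)\tau}
\]
is a modular form of weight $\nu+\frac32$ on some $\Gamma_1(L)$, where $L$ has the same prime factors as $D$. It is a cusp form if $\nu\geq1$. For $P=1$, it differs by a cusp form from the average over the genus of the coset $X_b$.

By Siegel's formula for cosets \cite{vanderBlij,ShimuraCongruence}, the coefficient of this average at $A\Delta$ is the product of the local densities of the coset. This product equals $\sigma_\infty(k,b)\prod_p\sigma_p(k,b)$. Indeed, at each place $v$ the two normalizations differ by $|\lambda|_v$ for a fixed rational Jacobian $\lambda$, and $\prod_v|\lambda|_v=1$.

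For a $t$-regular slice, write $A\Delta=gc$ with $g\mid D^\infty$ and $\gcd(c,D)=1$. Then $g$ is bounded in terms of $t$, and $c$ is not a square. Extracting the coefficients of index divisible by $g$ preserves cusp forms and introduces no new prime into the level. Only finitely many cosets $X_b$ occur, so Lemma \ref{lem:Duke} gives the claim for $\varphi=P$ with error $O(\Delta^{\frac{13}{28}+\e})$. This is acceptable by \eqref{eqn:lower}. The general case follows by uniform approximation, using (1).
\end{proof}

\section{Averaging over the slices}\label{sec:average}

We abbreviate $\sigma_p(j):=\sigma_p(k_j,b_j)$, and similarly for $\sigma_\infty(j)$ and $\fP(j)$.

\begin{lemma}\label{lem:beta}
For every prime $p$, we have $\beta_p=\int_{\Z_p}\sigma_p(j)\,dj$. If $n$ is $s$-admissible and $p\mid D$, then $\beta_p\gg1$.
\end{lemma}

\begin{proof}
The substitution $(n,j)\mapsto(k_j,b_j)$ is unimodular. Hence the integral, as a function of $n\in\Z_p$, is a density for the image of Haar measure under $F$. For each $n$, at most two $j$ have $\Delta_j=0$. By Lemma \ref{lem:densities} (2) and bounded convergence, the density is therefore continuous, and so it equals $\beta_p$.

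For the second claim, note that $\nabla F(\bl)=\frac12S\bx(\bl)$. By Hensel's Lemma, it suffices to find a solution of $Q(\bx)=N$ in the coset $-(U-2V)\bw+2U\Z_p^4$ for which $v_p(\bx)$ is bounded. Here $v_p(\bx)$ is the least valuation of a coordinate.

Let $\bx$ be any solution, and put $f:=v_p(2U)$. Since $\gcd(2U,U-2V)\mid4$, the inequality $f>v_p(4\bw)$ implies $v_p(\bx)\leq v_p(4\bw)$. So we may assume that $f$ is bounded. We may then also assume that $v_p(\bx)\geq f$, in which case the coset is $p^f\Z_p^4$.

If $v_p(N)$ is bounded, then so is $v_p(\bx)$. Otherwise $Q$ is isotropic at $p$, by admissibility. Choose isotropic $\bx_1,\bx_2\in p^f\Z_p^4$ with $\langle\bx_1,\bx_2\rangle\neq0$, depending only on $Q$ and $f$. For large $v_p(N)$, the vector $\bx_1+\frac N{2\langle\bx_1,\bx_2\rangle}\bx_2$ has the required properties.
\end{proof}

For $p\nmid D$, let $\chi_p(j):=\big(\frac{-d\Delta_j}p\big)$, and let $\overline\chi_p$ be its mean over $j$ modulo $p$. By Lemmas \ref{lem:poly} (1), \ref{lem:densities} (3), and \ref{lem:beta}, we have $|\beta_p-1|\leq\frac1p$ and
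\begin{equation}\label{eqn:local}
\sigma_p(j)=1+\frac{\chi_p(j)}p+O\left(\frac{\delta_{p\mid\Delta_j}}p\right),\qquad\beta_p=1+\frac{\overline\chi_p}p+O\left(\frac1{p^2}\right).
\end{equation}
Moreover, $|\overline\chi_p|\leq\frac1p$ unless $p\mid N$. Hence $\fS':=\prod_{p\nmid D}\beta_p$ converges absolutely and satisfies $\fS'\gg\frac1{\log N}$. For admissible $n$, we have $\fS\asymp\fS'$.

We write $\E$ for the average over $j\in\cJ$.

\begin{proposition}\label{prop:average}
Let $n\to\infty$ with $n\geq U^3(\log n)^{99}$.
\begin{enumerate}
\item We have $\E\,\fP(j)^2\ll\fS'^2$.
\item For each continuous function $\psi$ on $[-1,1]$, we have
\[
\E\,\psi(u_j)\prod_p\sigma_p(j)=\frac\fS2\int_{-1}^1\psi(u)\,du+o(\fS').
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Put $y:=J^{\frac13}\gg(\log n)^{\frac{33}2}$, and set
\[
Z(j):=\frac{\fP(j)}{\fS'},\qquad Z_z(j):=\prod_{\substack{p\leq z\\p\nmid D}}\frac{\sigma_p(j)}{\beta_p}.
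\]
Each factor is at most $1+\frac3p$, so $Z_z(j)\ll(\log z)^3$ for $z\geq2$.

The integer $N\Delta_j$ has $O(\log n)$ prime factors. Hence \eqref{eqn:tail} and \eqref{eqn:local} give, for every $j\in\cJ$,
\begin{equation}\label{eqn:large}
\log\frac{Z(j)}{Z_y(j)}\ll y^{-\frac18}(\log n)^2\ll(\log n)^{-\frac1{16}}.
\end{equation}

Next let $2\leq z\leq y$ and $\eta_p(j):=(\chi_p(j)-\overline\chi_p)/p$. Omitting the primes $p\mid D$ from all sums, we have
\[
\log\frac{Z_y(j)}{Z_z(j)}=\sum_{z<p\leq y}\eta_p(j)+O\Bigg(\frac1z+\sum_{\substack{z<p\leq y\\p\mid\Delta_j}}\frac1p\Bigg).
\]
For $p\neq p'$, the function $\eta_p\eta_{p'}$ has period $pp'$, mean zero, and size $O(\frac1{pp'})$. Hence $\E\,\eta_p\eta_{p'}\ll\frac1J$. Since $\Delta_j$ has at most two roots modulo $p$, we obtain
\[
\E\Bigg(\sum_{z<p\leq y}\eta_p(j)\Bigg)^2\ll\frac1z+\frac{y^2}J\ll\frac1z,\qquad\E\sum_{\substack{z<p\leq y\\p\mid\Delta_j}}\frac1p\ll\frac1z.
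\]
By Markov's inequality and \eqref{eqn:large}, all but a proportion $O(z^{-\frac13})$ of the $j\in\cJ$ satisfy
\begin{equation}\label{eqn:close}
\log\frac{Z(j)}{Z_z(j)}\ll z^{-\frac13}+(\log n)^{-\frac1{16}}.
\end{equation}

In particular, $Z(j)\ll(\log z)^3$ outside a proportion $O(z^{-\frac13})$. By \eqref{eqn:large}, we also have $Z(j)\ll(\log y)^3$ for all $j$. Summing over dyadic $z\leq y$ gives $\E\,Z(j)^2\ll1$, which is (1).

Using \eqref{eqn:close}, and the Cauchy--Schwarz inequality on the exceptional set, we deduce that for fixed $z$
\[
\E|Z(j)-Z_z(j)|\ll z^{-\frac16}+o(1).
\]
It remains to average $\psi(u_j)Z_z(j)\prod_{p\mid D}\sigma_p(j)$. This involves a fixed finite set of primes. By Lemmas \ref{lem:densities} (2) and \ref{lem:poly} (2), each factor $\sigma_p(j)$ is bounded, and it is periodic modulo $p^{t'}$ outside a union of classes of density $O_p(p^{-\frac t2})$.

We split $\cJ$ into residue classes and recognize Riemann sums, letting first $J\to\infty$ and then $t\to\infty$. By the Chinese Remainder Theorem and Lemma \ref{lem:beta}, the average is
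\[
\frac12\prod_{p\mid D}\beta_p\int_{-1}^1\psi(u)\,du+o(1).
\]
Multiplying by $\fS'$ and letting $z\to\infty$ proves (2).
\end{proof}

\section{Proof of Theorem \ref{thm:main} and Corollary \ref{cor:strong}}\label{sec:main}

Let $\mu$ be the invariant probability measure on the ellipsoid $Q=1$. In the coordinates $(u,\bo)$ of \eqref{eqn:polar}, we have $d\mu=\frac2\pi\sqrt{1-u^2}\,du\,d\bo$.

\begin{theorem}\label{thm:general}
Let $n$ be $s$-admissible for \eqref{eqn:F}.
\begin{enumerate}
\item Let $\mathcal O$ be a nonempty open subset of the ellipsoid. There is a constant $C=C(S,\bw,s,\mathcal O)$ such that for $n\geq CU^3$, equation \eqref{eqn:F} has a solution with $\bx(\bl)/\sqrt N\in\mathcal O$.
\item Let $\varphi$ be continuous on the ellipsoid. As $n\to\infty$ with $n\geq U^3(\log n)^{99}$, we have
\[
\sum_{F(\bl)=n}\varphi\left(\frac{\bx(\bl)}{\sqrt N}\right)=\frac{4\pi^2\fS\,n}{\sqrt d\,U^2}\left(\int\varphi\,d\mu+o(1)\right).
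\]
\end{enumerate}
\end{theorem}

\begin{proof}
For continuous $\varphi$, put
\[
\varphi_u(\bo):=\varphi\left(u\frac{\bw}{\sqrt A}+\sqrt{1-u^2}\,\bo\right),\qquad\Phi(u):=\int_\Omega\varphi_u\,d\bo.
\]
The functions $\varphi_u$ with $|u|\leq1$ form a compact set.

(1) Let $p\mid D$. By Lemma \ref{lem:beta}, the bounded function $\sigma_p(j)$ has integral $\gg1$. By Lemma \ref{lem:poly} (2), there are a bounded $t$ and some $j\in\Z_p$ with $\sigma_p(j)\gg1$ and $p^t\nmid\Delta_j$. By Lemma \ref{lem:densities} (2), both conditions persist on a class modulo a bounded power of $p$.

We combine these classes with one supplied by Lemma \ref{lem:poly} (3) for a fixed prime. This gives a class of $j$, to a bounded modulus, in which every slice with $j\in\cJ$ is $t$-regular and has $\prod_{p\mid D}\sigma_p(j)\gg1$.

Choose a nonzero $\varphi\geq0$ supported in $\mathcal O$, and a compact interval $I\subset(-1,1)$ of positive length on which $\Phi>0$. If $C$ is large, then so is $J$, and our class contains a $j$ with $u_j\in I$. By \eqref{eqn:Delta}, we have $\Delta_j\gg\frac nU\geq C$. Proposition \ref{prop:slice} (2) now shows that the sum of $\varphi_{u_j}$ over this slice is positive.

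(2) Fix $t$. Let $\mathcal B$ be the set of $j\in\cJ$ for which the slice is not $t$-regular or $|u_j|>1-\frac1t$. By \eqref{eqn:irregular}, $\#\mathcal B\ll(\frac1t+o(1))J$. Proposition \ref{prop:average} (1) and the Cauchy--Schwarz inequality give
\[
\sum_{j\in\mathcal B}\sqrt{\Delta_j}\,\fP(j)\ll\left(t^{-\frac12}+o(1)\right)\frac{\fS'N}{U^3},\qquad\sum_{j\in\cJ}\sqrt{\Delta_j}\,\fP(j)\ll\frac{\fS'N}{U^3}.
\]
We apply Proposition \ref{prop:slice} (1) for $j\in\mathcal B$. For the other $j\in\cJ$, we have $\Delta_j\to\infty$ uniformly, and we apply Proposition \ref{prop:slice} (2). The slices with $\Delta_j=0$ contribute $O(1)$, which is negligible. Letting $t\to\infty$, we find that the sum in (2) equals
\[
\sum_{j\in\cJ}\sigma_\infty(j)\Phi(u_j)\prod_p\sigma_p(j)+o\left(\frac{\fS'N}{U^3}\right).
\]
By Lemma \ref{lem:densities} (1) and \eqref{eqn:Delta}, we have $J\sigma_\infty(j)=\frac{2\pi N}{\sqrt d\,U^3}\sqrt{1-u_j^2}$. By Proposition \ref{prop:average} (2), the last display is therefore
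\[
\frac{\pi\fS N}{\sqrt d\,U^3}\int_{-1}^1\sqrt{1-u^2}\,\Phi(u)\,du+o\left(\frac{\fS'N}{U^3}\right)=\frac{\pi^2\fS N}{2\sqrt d\,U^3}\int\varphi\,d\mu+o\left(\frac{\fS'N}{U^3}\right).
\]
The claim follows, since $N\sim8Un$ and $\fS\asymp\fS'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Here $x_i=2(m-2)\ell_i-(m-4)$, so $x_i>0$ implies $\ell_i\geq0$. Part (1) follows from Theorem \ref{thm:general} (1), with $\mathcal O$ the open positive orthant.

For (2), the hypothesis implies $n\geq U^3(\log n)^{99}$ for large $n$, as one sees by separating the cases $n\geq m^4$ and $n<m^4$. Taking $\varphi=1$ in Theorem \ref{thm:general} (2) evaluates $r^*_{m,\ba}(n)$. The condition $\ell_i\geq0$ implies $x_i\geq-m=-o(\sqrt N)$. The positive orthant has $\mu$-measure $\frac1{16}$, and its boundary has measure zero. Approximating its indicator from above and below completes the proof.
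\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:strong}]
After multiplying $Q$ and $N$ by $4$, we may assume the hypotheses on $S$ and $\bw$ from Section \ref{sec:slices}. We may also assume that $|r|\leq\frac M2$. Let $g:=\gcd(2M,M+2r)$, which divides $4$, and take $(U,V)=\frac1g(2M,M+2r)$. Then $\bx(\bl)=\frac4g(M\bl+r\bw)$.

Hence $Q(M\bl+r\bw)=N$ is equivalent to \eqref{eqn:F} for some rational $n\asymp\frac NM$. By local solvability, $n$ is an integer. It is admissible after increasing $s$ by a bounded amount. Now apply Theorem \ref{thm:general} (1).
\end{proof}

\section{Proof of Theorem \ref{thm:sharp}}\label{sec:sharp}

From now on, $U=m-2$ and $V=1$. Thus $n=Uk+b$ on the slice $\cS(k,b)$.

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
(1) Let $T\geq U$. If $\bl\in\N_0^4$ and $F(\bl)\leq T$, then $0\leq G(\bl)\leq\frac TU$ and $0\leq B(\bl)\ll\sqrt{T/U}$. So $O((T/U)^{\frac32})$ integers up to $T$ are represented.

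On the other hand, let $p\mid D$. For $\bl=\bm0$ and $\bl=(1,0,0,0)$, we have $x_1=2-U$ and $x_1=2+U$, respectively. One of these has valuation at most $2$. By Hensel's Lemma, every $n$ congruent to the corresponding $F(\bl)$ modulo a bounded power of $p$ is represented over $\Z_p$ with $v_p(\bx)$ bounded. If $Q$ is anisotropic at $p$, then $v_p(N)$ is bounded too. For $p\nmid D$, every $n$ is represented, since $\beta_p>0$.

Hence, for suitable $s$, the $s$-admissible integers contain a class to a bounded modulus. Take $T=\tau U^3$ with $\tau>0$ small. Then $\gg\tau U^3$ integers up to $T$ are admissible, while only $O(\tau^{\frac32}U^3)$ are represented.

(2) Let $\ba=\bm1$, and assume that $C\geq1$. Fix a large $z$, let $U\to\infty$ through the primes, and put $K:=2CU^2$. Let $\mathcal R$ be the set of pairs $(k,b)$ with
\[
K\leq k\leq2K,\qquad b>0,\qquad\tfrac{13}2k<b^2<\tfrac{15}2k,
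\]
and with $\Delta(k,b)\equiv-1\pmod p$ for all odd primes $p\leq z$. For such a pair, $n=Uk+b\geq Cm^3$ once $U$ is large. The solutions for $n$ lie in the slices $\cS(k+j,b-Uj)$ with $j\ll_C1$. Put
\[
T_j:=\sum_{(k,b)\in\mathcal R}\#\cS(k+j,b-Uj).
\]
This counts those $\bl\in\Z^4$ in a region of diameter $O(\sqrt K)$ that satisfy certain congruences modulo the odd primes $p\leq z$.

Modulo an odd prime $p$, each pair $(k,b)$ comes from exactly $p^2+p\big(\frac{-\Delta}p\big)$ vectors $\bl$. There are $p$ pairs with $\Delta\equiv-1$, one for each $b$. For $j=0$, the congruence on $\bl$ therefore has density $\frac1p(1+\frac1p)$. For $p\nmid j$, the difference $\Delta(k+j,b-Uj)-\Delta(k,b)$ is linear in $b$ with leading coefficient $2Uj$. The symbols then cancel, and the density is $\frac1p$. For $p\mid j$, it is at most $\frac1p(1+\frac1p)$. Hence, for $U$ large in terms of $C$ and $z$,
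\[
T_0\gg K^2\prod_{2<p\leq z}\frac1p\left(1+\frac1p\right),\qquad\sum_{j\neq0}T_j\ll_CK^2\prod_{2<p\leq z}\frac1p.
\]
If $z$ is large enough, then some $(k,b)\in\mathcal R$ must have $\#\cS(k,b)>(1-\e)r^*_{m,\bm1}(n)$.

Every point of this slice has positive coordinates. Indeed, a nonpositive coordinate would give $b^2\leq3(2k+b)$ by the Cauchy--Schwarz inequality. This proves the first inequality. For the second, repeat the argument with $b<0$; such slices do not meet $\N_0^4$.

(3) Suppose that $n=p_m(\ell_1)+p_m(\ell_2)+p_m(\ell_3)\leq Cm^3$. Then $n=Uk+b$, where $b=\sum\ell_i\ll_Cm$ and $k=\sum\binom{\ell_i}2\ll_Cm^2$. With $x=\ell_1-\ell_2$ and $y=\ell_2-\ell_3$, we have
\[
3(2k+b)-b^2=2\left(x^2+xy+y^2\right).
\]
The form $x^2+xy+y^2$ represents $O(T/\sqrt{\log T})$ integers up to $T$, by the classical theorem of Landau and Bernays. So each $b$ allows only $O_C(m^2/\sqrt{\log m})$ values of $k$.
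\end{proof}

\section{Proof of Theorem \ref{thm:Legendre}}\label{sec:Legendre}

Consider the system
\begin{equation}\label{eqn:Cauchy}
\sum_{1\leq i\leq\kappa}\ell_i=b,\qquad\sum_{1\leq i\leq\kappa}\ell_i^2=a,\qquad\bl\in\N_0^\kappa,
\end{equation}
where $a\equiv b\pmod2$. A solution requires $\sqrt a\leq b\leq\sqrt{\kappa a}$. For $\kappa=4$ and odd $b$, Cauchy solved it when $b$ lies roughly between $\sqrt{3a}$ and $2\sqrt a$. Duke's theorem extends this to almost the whole range.

\begin{lemma}\label{lem:Cauchy}
Fix $\kappa\geq4$, $\e>0$, and $t\geq4$. Let $a$ be large, and suppose that $(1+\e)\sqrt a\leq b\leq(\sqrt\kappa-\e)\sqrt a$.
\begin{enumerate}
\item If $\kappa=4$ and $2^t\nmid\Delta=4a-b^2$, then \eqref{eqn:Cauchy} is solvable if and only if $\Delta$ is a sum of three squares.
\item If $\kappa\geq5$, then \eqref{eqn:Cauchy} is solvable.
\end{enumerate}
\end{lemma}

\begin{proof}
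(1) The substitution
\[
4\bl=(b+y_1+y_2+y_3,\ b+y_1-y_2-y_3,\ b-y_1+y_2-y_3,\ b-y_1-y_2+y_3)
\]
turns the two equations into $y_1^2+y_2^2+y_3^2=\Delta$, and integral $\bl$ gives integral $\by$. If $b$ is even, then every integral solution $\by$ gives an integral $\bl$. If $b$ is odd, then $\Delta\equiv3\pmod8$, and exactly one of $\pm\by$ does. Thus the slice has $r_3(\Delta)$ or $\frac12r_3(\Delta)$ points, where $r_3$ counts representations by three squares.

If this number is nonzero, then it is $\gg_t\Delta^{0.49}$, by Gauss's formula and Siegel's bound for the class number. Lemma \ref{lem:Duke} does not exclude squares when $\nu\geq1$. The proof of Proposition \ref{prop:slice} (2) therefore shows that the points equidistribute.

For each ratio $b/\sqrt a\in(1,2)$, the corresponding real sphere meets the open positive orthant, namely in a multiple of $(1,\lambda,\lambda,\lambda)$ with $0<\lambda<1$. Testing against $\prod_i\max(\ell_i/\sqrt a,0)$, and using that $b/\sqrt a$ lies in a compact interval, gives the claim.

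(2) The system has a real solution proportional to $(1,\lambda,\dots,\lambda)$, with $\lambda$ in a compact subinterval of $(0,1)$. Round its last $\kappa-4$ coordinates to nearby integers so that $b':=b-\sum_{i\geq5}\ell_i$ is odd. Then $a':=a-\sum_{i\geq5}\ell_i^2$ is odd, and $b'/\sqrt{a'}$ lies in a compact subinterval of $(1,2)$. Since $4a'-b'^2\equiv3\pmod8$, part (1) applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Legendre}]
We have $n\notin\mathcal E_\kappa(m)$ if and only if \eqref{eqn:Cauchy} is solvable for some $b\equiv n\pmod U$, where $a=2k+b$ and $k=\frac{n-b}U$. Put $X:=\sqrt{2n/U}$ and $\xi:=X/U$, so that
\[
n=\tfrac12\xi^2U^3,\qquad dn=U^3\xi\,d\xi,\qquad a=X^2+\left(1-\tfrac2U\right)b.
\]
A solution therefore requires
\begin{equation}\label{eqn:window}
X-O(1)\leq b\leq\sqrt\kappa X+O(1).
\end{equation}
Conversely, Lemma \ref{lem:Cauchy} applies if $X$ is large and $(1+2\e)X\leq b\leq(\sqrt\kappa-2\e)X$.

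As $n$ runs through $U$ consecutive integers, $X$ changes by $O(1)$, and each class modulo $U$ occurs once. Among the integers $n\ll U^3$, only $O(\e U^3)$ therefore have $\xi<\e$, or have a $b$ that satisfies \eqref{eqn:window} but lies outside the smaller range. We discard these when counting, and let $\e\to0$ at the end.

(2) Every class meets the smaller range if $(\sqrt\kappa-1-4\e)\xi>1$. Some class misses \eqref{eqn:window} if $(\sqrt\kappa-1)\xi<1-\e$. Hence the largest exception has $\xi\to(\sqrt\kappa-1)^{-1}$, and
\[
\#\mathcal E_\kappa(m)\sim U^3\int_0^{\frac1{\sqrt\kappa-1}}\left(1-\left(\sqrt\kappa-1\right)\xi\right)\xi\,d\xi=\frac{U^3}{6(\sqrt\kappa-1)^2}.
\]

(1) We first claim that, of two consecutive pairs $(k,b)$ and $(k-1,b+U)$, at least one has $\Delta$ equal to a sum of three squares with $16\nmid\Delta$. This holds for any pair with odd second entry. Since $4\nmid m$, the only other case is $4\mid U$ and $b=2c$. Then
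\begin{equation}\label{eqn:even}
\frac\Delta4=2k+2c-c^2
\end{equation}
changes by $2$ modulo $4$ from one pair to the next. One of its two values is therefore $1$ or $2$ modulo $4$, which proves the claim. Hence $n$ is represented if $(1-4\e)\xi>2$, and $\max\mathcal E_4(m)\leq(2+o(1))U^3$.

For the lower bound, let $X_0:=(2-\e)U$. Choose $b=\frac32X_0+O(1)$ with $b\equiv2\pmod4$, and $k=\frac12X_0^2+O(1)$ with $8\mid2k+b$. For $n=Uk+b$, we have $X=X_0+O(1)$. So $b$ is the only integer of its class that satisfies \eqref{eqn:window}. By \eqref{eqn:even}, $\frac\Delta4\equiv7\pmod8$, and this slice is empty. Thus $n\in\mathcal E_4(m)$, with $n\sim\frac12(2-\e)^2U^3$.

It remains to count the exceptions with $\xi<2$. The interval $(X,2X)$ contains at most two $b\equiv n\pmod U$. If it contains two, then $n$ is represented, by the claim. The number of $n$ for which it contains none is asymptotic to
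\[
U^3\int_0^1(1-\xi)\xi\,d\xi=\frac{U^3}6.
\]
The number for which it contains exactly one is asymptotic to
\[
U^3\int_0^2\min(\xi,2-\xi)\,\xi\,d\xi=U^3.
\]
Up to a negligible set, these last integers correspond bijectively to the pairs $(k,b)$ for which $(k/U^2,b/U)$ lies in a fixed plane region. Such pairs are equidistributed modulo every fixed power of $2$.

Half of them have $b$ even, and for these \eqref{eqn:even} is equidistributed modulo powers of $2$. The integers that are not sums of three squares have density $\sum_{i\geq0}\frac1{8\cdot4^i}=\frac16$, and the pairs with $2^t\mid\Delta$ have density $O(2^{-t})$. By Lemma \ref{lem:Cauchy} (1) with $t$ arbitrarily large, a proportion $\frac1{12}$ of these $n$ are exceptions. Therefore
\[
\#\mathcal E_4(m)\sim\frac{U^3}6+\frac{U^3}{12}=\frac{U^3}4.\qedhere
\]
\end{proof}

\end{document}
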